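\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bd}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\lin}[1]{\langle #1\rangle}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Sh}{\mathrm{Sh}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
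\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\BAR}{Bar}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ad}{ad}

\title[The Quillen and sharbly spectral sequences]{The Quillen and sharbly spectral sequences coincide and are computed by canonical forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Pal and Payne showed that the Quillen and sharbly Hopf structures on Steinberg homology agree. We lift this to filtered spaces. Over any Pr\"ufer domain $R$, the rank-filtered space $BK(R)$, with its product and coproduct, is equivalent to a complex with one cube for each sharbly. For $R=\Z$ we use this model to determine every page of the real Quillen spectral sequence from the second on, with all of its differentials. Along the way we prove the conjecture of Brown--Chan--Galatius--Payne that the tensor algebra on all canonical forms of compact type embeds in the weight zero compactly supported cohomology of the moduli of abelian varieties.
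\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $R$ be a Pr\"ufer domain, for instance a Dedekind domain, with fraction field $F$. The rank filtration on $BK(R)$ gives the Quillen spectral sequence, with first page
\[
E^1_{n,k}=\bigoplus_P H_k\bigl(\GL(P);\St(P_F)\bigr).
\]
The sum is over isomorphism classes of projective modules of rank $n$, and $P_F=P\otimes_RF$. Brown--Chan--Galatius--Payne \cite{BCGP} use a filtered product and coproduct on $BK(R)$ to make each page a Hopf algebra. Ash--Miller--Patzt \cite{AMP} give a Hopf structure on the first page by formulas on sharblies; see \cite{MPP} for Dedekind domains. Pal and Payne \cite{PP} proved that the two structures on $E^1$ agree, for a PID and rational coefficients. We show that sharblies model the filtered space itself, and then use them to compute the spectral sequence for $\Z$.

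A \emph{sharbly} of rank $n$ and degree $m$ is an isomorphism class $x=[P;v_1,\dots,v_m]$, where $P$ is finitely generated projective of rank $n$ and the $v_i$ are nonzero vectors spanning $P_F$. Let $\cS$ be the free abelian group on sharblies, filtered by rank. A symbol containing a zero vector is read as $0$. For $I\subseteq\{1,\dots,m\}$, set $P_I=P\cap\lin{v_i:i\in I}$ and
\[
x|I=[P_I;(v_i)_{i\in I}],\qquad x/I=[P/P_I;(\bar v_j)_{j\notin I}].
\]
Write $x\setminus i$ for the restriction to the complement of $i$, and $\sigma_I$ for the shuffle that lists $I$ before its complement. The product on $\cS$ is direct sum, with the lists concatenated. The coproduct and differential are
\begin{equation}\label{eq:formulas}
\Delta x=\sum_I\sgn(\sigma_I)\;x|I\otimes x/I,\qquad \bd x=\sum_{i=1}^m(-1)^i\bigl(x\setminus i-x/i\bigr).
\end{equation}

\begin{theorem}\label{thm:main}
For every Pr\"ufer domain $R$ there is a filtered CW complex $|Z|$, with a filtered cellular product and coproduct, whose cellular chains are $\cS$ with the operations above. There are filtered maps
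\[
|Z|\longleftarrow|N_\bullet Y|\longrightarrow BK(R)
\]
that commute strictly with products and coproducts and are weak equivalences on each stage of the filtration. Hence, for any coefficient ring, the Quillen spectral sequence is isomorphic from $E^1$ on to the spectral sequence of $(\cS,\bd)$. Over any field this is an isomorphism of spectral sequences of Hopf algebras.
\end{theorem}

\noindent The theorem of \cite{PP} is the statement about $E^1$ for a PID and rational coefficients.

Now take $R=\Z$ and real coefficients, and let $(E_r,d_r)$ be the dual, cohomological spectral sequence, in which $d_r$ raises rank by $r$. For odd $g\ge3$, consider the canonical form
\[
\omega_g=\tr\bigl((Q^{-1}dQ)^{2g-1}\bigr)
\]
on positive definite matrices $Q$. Throughout, $J$ denotes a nonempty finite set of odd integers $\ge3$, and $\omega_J=\bigwedge_{g\in J}\omega_g$. Integrating $\omega_J$ over sharblies gives a class $\alpha_J\in E_1$ of rank $\max J$ and total degree $1+\deg\omega_J$. We abbreviate $\alpha_{\{g\}}$ to $\alpha_g$. Let $\eps$ be the functional that is $1$ on sharblies of degree one and $0$ on all others. We write $\R\lin{\cdots}$ for a free associative algebra.

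\begin{theorem}\label{thm:pages}
The Quillen spectral sequence for $\Z$ has the following structure.
\begin{enumerate}
\item The classes $\eps$ and $\alpha_J$ are primitive and generate a Hopf subalgebra
\[
M\cong\Lambda[\eps]\otimes\R\lin{\alpha_J:\text{all }J}\subseteq E_1 .
\]
For any prime $\ell$, the rank $n$ part of $M$ is the generalized eigenspace of the Hecke operator $T_\ell$ with eigenvalue $1+\ell+\dots+\ell^{n-1}$.
\item The differential $d_1$ is the graded commutator with $\eps$. It is nonzero, it vanishes on $M$, and $M\to E_2$ is an isomorphism.
\item For each odd $g\ge3$, we have $d_{g-1}=0$ and
\[
E_{g-1}=E_g=\Lambda[\eps]\otimes\R[\alpha_3,\alpha_5,\dots,\alpha_{g-2}]\otimes\R\lin{\alpha_J:\min J\ge g}.
\]
The derivation $d_g$ sends $\alpha_{\{g\}\cup J}$ to $\alpha_g\alpha_J-\alpha_J\alpha_g$ for $\min J>g$, and it kills the other generators.
\end{enumerate}
\end{theorem}

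\noindent In particular $d_r\ne0$ exactly when $r$ is odd, and $E_\infty=\Lambda[\eps]\otimes\R[\alpha_3,\alpha_5,\dots]$.

Let $\cA=\bigsqcup_g\cA_g$ be the moduli space of principally polarized abelian varieties. The following is \cite[Conjecture~1.16]{BCGP}, where the span of the $\alpha_J$ is denoted $\Omega_c^*[-1]\otimes\R$.

\begin{cor}\label{cor:conj}
The map $\R\lin{\alpha_J:\text{all }J}\to W_0H_c^*(\cA;\R)$ is injective.
\end{cor}

Several earlier works are close to these results. The differential $\bd$, in antisymmetrized form, is due to Patzt and Willwacher \cite{PW}, who proved that for $R=\Z$ it computes the rational homology of $BK(\Z)$. Theorem~\ref{thm:main} refines that statement to filtered spaces with product and coproduct, over any Pr\"ufer domain. Our cubes are modeled on the cubical space of graphs in \cite{BCGP}. Deletion--contraction complexes of matroids appear in \cite{BBZ}, and a cobracket formula for $d^1$ in a rank spectral sequence for fields appears in \cite{KRS}.

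Corollary~\ref{cor:conj} was known in genus at most $9$ \cite{BCGP}. The subalgebra generated by the singleton classes $\alpha_g$ was shown to be free by Brown--Panzer--Portner \cite{BPP}; see also \cite[Theorem~B]{PW}. An abstract spectral sequence starting from the full tensor algebra was constructed in \cite{BCGP} as evidence for the conjecture. Franke \cite{Franke} described the trivial Hecke eigenspace additively, in terms of compact duals of Levi subgroups, and Deng \cite{Deng} uses this description in his proof of the Church--Farb--Putman conjecture. Theorem~\ref{thm:pages}(1) is a multiplicative counterpart of Franke's theorem. Our proof uses Zucker's theorem on $L^p$-cohomology in place of Eisenstein series. A Koszul duality between $E^1$ and the reductive Borel--Serre spaces of \cite{CJ} was anticipated in the introduction of \cite{BCGP}.

Section~\ref{sec:waldhausen} proves Theorem~\ref{thm:main}. Section~\ref{sec:hecke} shows that $d^1$ is acyclic away from the trivial Hecke eigenvalue. Sections~\ref{sec:forms} and~\ref{sec:rbs} compute the trivial eigenspace in the homology of the cobar construction of $\cS$, the first giving a lower bound and the second an upper bound. Section~\ref{sec:pages} returns to $\cS$ by Koszul duality.

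\section{Preliminaries}

We fix notation for sharblies and the Waldhausen construction, and state the facts about symmetric spaces that we need.

\subsection{Sharblies}\label{sec:sharblies}

Finitely generated torsion-free modules over a Pr\"ufer domain are projective. Thus $P_I$ and $P/P_I$ are finitely generated projective, and \eqref{eq:formulas} makes sense. Decompose
\[
\bd=\bd_0+\bd_L+\bd_R,
\]
where $\bd_0$ consists of the deletions that preserve rank, $\bd_R$ of the deletions that lower it, and $\bd_L$ of the contractions. Writing $\Delta x=\sum x'\otimes x''$ for $x$ of degree $m$, we have
\begin{equation}\label{eq:LR}
\bd_Lx=\sum\eps(x')\,x'',\qquad \bd_Rx=(-1)^m\sum x'\,\eps(x'').
\end{equation}
Both lower rank by one. So the spectral sequence of $\cS$ has $E^1=H(\cS,\bd_0)$ and $d^1=\bd_L+\bd_R$. We multiply functionals by $(fh)(x)=\sum f(x')h(x'')$. The transpose of $d^1$ is then $f\mapsto\eps f-(-1)^{|f|}f\eps$. Direct inspection in degree two gives $\eps\bd_0=\eps\bd=0$ and $\eps^2=0$.

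For an $n$-dimensional vector space $V$, let $\Sh(V)$ be the complex whose basis is the set of spanning lists of nonzero vectors, with differential $\bd_0$. By Lee--Szczarba \cite{LS}, its homology is $\St(V)$ in degree $n$, and a basis of $V$ represents its apartment class. The group $\GL(P)$ permutes the basis of $\Sh(P_F)$ freely, and $(\cS,\bd_0)$ is the sum of the coinvariant complexes.

\subsection{The Waldhausen construction}

Let $S_p$ be the groupoid of diagrams $(P_{i,j})_{0\le i\le j\le p}$ consisting of a flag of direct summands $0=P_{0,0}\subseteq\dots\subseteq P_{0,p}$ of a finitely generated projective module, together with chosen quotients $P_{i,j}=P_{0,j}/P_{0,i}$. Then $BK(R)=|N_\bullet S_\bullet|$, filtered by the rank of $P_{0,p}$. The product is direct sum. The coproduct of \cite[Section~3]{BCGP} is a case of a map defined naturally for every bisimplicial set $W$:
\[
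\Phi\colon|W|\cong|\mathrm{es}(W)|\longrightarrow|W|\times|W|.
\]
Here $\mathrm{es}(W)_{p,q}=W_{2p+1,q}$ is the edgewise subdivision, and the arrow restricts to the first and last $p+1$ vertices.

\subsection{Canonical forms}\label{sec:canonical}

Let $V$ be a rational vector space of dimension $n\ge1$. Let $X=X(V)$ be the space of positive definite elements of $\mathrm{Sym}^2V_\R$ modulo scalars. Let $\Omega$ be the real exterior Hopf algebra on primitive generators $\omega_3,\omega_5,\dots$, and let $\Omega_n=\Omega/(\omega_g:g>n)$. Classically, $\Omega_n$ is the algebra of $\GL(V_\R)$-invariant forms on $X$, all of which are closed; see \cite{Borel,Brown2}. For odd $n\geq 3$, the product $\omega_3\omega_5\cdots\omega_n$ is a volume form.

The graded dual of $\Omega$ is an exterior algebra on generators $y_g$, and the dual of $\Omega_n$ is the subalgebra $A_n$ generated by the $y_g$ with $g\le n$. We will use the algebra
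\[
A=\bigoplus_{n\ge0}A_n\,\xi^n,
\]
where the central variable $\xi$ has degree zero and records the rank. We identify $A_n$ with $A_n\xi^n$.

\subsection{Compactifications}\label{sec:compact}

Let $\overline X$ be the Borel--Serre partial compactification \cite{BS}. It is a contractible manifold with corners. Its closed faces are contractible and indexed by flags in $V$, and this identifies $\bd\overline X$ with the Tits building up to homotopy. Given a rational basis, write $Q=uau^{\mathsf T}$ with $u$ upper unitriangular and $a$ diagonal. Then $u$ and the ratios $a_{k+1}/a_k\in[0,\infty)$ are coordinates on the corner of the associated complete flag.

The reductive Borel--Serre space $\widehat X$ is the quotient of $\overline X$ obtained by collapsing the unipotent directions in each face. Its stratum for a flag $V_\bullet$ is $\prod_jX(V_j/V_{j-1})$, and in the coordinates above the projection to this stratum retains the diagonal blocks. The group $\GL(V)$ acts on both spaces. The quotients by a neat arithmetic group $\Gamma$ are compact Hausdorff. We use sheaf cohomology for these spaces.

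\begin{theorem}[{Zucker \cite[Theorem~3.1.10]{Zucker}}]\label{thm:zucker}
Let $p<\infty$ be sufficiently large in terms of $n$. The sheaves on $\Gamma\backslash\widehat X$ of smooth forms $\eta$ on $\Gamma\backslash X$ for which $\eta$ and $d\eta$ are locally $L^p$ form a fine resolution of the constant sheaf. Thus $H^*(\Gamma\backslash\widehat X)$ is the $L^p$-cohomology of $\Gamma\backslash X$.
\end{theorem}

\noindent By de Rham regularization \cite[Section~12]{GT}, the same cohomology is computed by the Banach complex of measurable forms $\eta$ such that $\eta$ and its distributional derivative $d\eta$ are in $L^p$.

\section{Comparing with the Waldhausen construction}\label{sec:waldhausen}

A \emph{marking} of a diagram in $S_p$ is a finite list of pairs $(v,\chi)$, where $v\in P_{0,p}\otimes F$ is nonzero and $\chi\colon[p]\to[1]$ is a monotone surjection. We require that, for each $j$, the vectors $v$ with $\chi(j)=1$ span $P_{0,j}\otimes F$. Let $Y_p$ be the groupoid of marked diagrams.

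A monotone map $\theta\colon[r]\to[p]$ acts on a pair as follows. If $\chi\theta\equiv0$, discard the pair. Otherwise replace it by $(\bar v,\chi\theta)$, where $\bar v$ is the image of $v$ in $P_{\theta(0),\theta(r)}\otimes F$, and discard it if $\bar v=0$. The last condition holds whenever $\chi\theta\equiv1$. This makes $Y$ a simplicial groupoid over $S_\bullet$, filtered by rank. Let $Z_p$ be the set of isomorphism classes in $Y_p$. Direct sum, with markings concatenated, defines products on $Y$ and $Z$.

\begin{lemma}\label{lem:equiv}
The maps $|Z|\leftarrow|N_\bullet Y|\to BK(R)$ are weak equivalences on each stage of the filtration.
\end{lemma}

\begin{proof}
A marked diagram has no nontrivial automorphisms, because its vectors span. This proves the claim for the left map.

For the right map, fix $q$. A map of simplicial sets is a weak equivalence if its pullback to every simplex of the target is contractible \cite[Lemma~1.4.A]{Wald}. The filtration on $Y$ is pulled back from $S_\bullet$. So it suffices to show that the pullback $W$ of $N_qY$ along any map $\Delta^p\to N_qS_\bullet$ is contractible.

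Such a map is a string of isomorphic diagrams. Let $\mathbf P$ be the first of them. An $r$-simplex of $W$ is a map $\theta\colon[r]\to[p]$ together with a marking $w$ of $\theta^*\mathbf P$. Choose a marking $s$ of $\mathbf P$, for example from a basis adapted to the flag. It defines a section of $W\to\Delta^p$.

For a simplex $\eta\colon[r]\to[1]$ of $\Delta^1$, let $\eta\cdot w$ be the list obtained by replacing each $\chi$ by $\min(\chi,\eta)$ and discarding the pairs for which this is zero. This operation commutes with simplicial operators. The concatenation of $\eta\cdot w$ with a marking of the same diagram, in either order, is again a marking. Writing $*$ for concatenation, the formulas
\[
(\eta,w)\mapsto w*(\eta\cdot\theta^*s),\qquad(\eta,w)\mapsto(\eta\cdot w)*\theta^*s
\]
therefore define homotopies from the identity of $W$, and from the composite $W\to\Delta^p\xrightarrow{s}W$, to one and the same map. Hence $W\simeq\Delta^p$.
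\end{proof}

\begin{lemma}\label{lem:cubes}
The space $|Z|$ has a CW structure with one $m$-cube for each sharbly of degree $m$. The filtration is by subcomplexes, and the product and $\Phi$ are cellular. The induced structure on cellular chains is that of $\cS$.
\end{lemma}

\begin{proof}
Let $x=[P;v_1,\dots,v_m]$. A $p$-simplex of $(\Delta^1)^m$ is a tuple of monotone maps $\chi_i\colon[p]\to[1]$. Put $I_j=\{i:\chi_i(j)=1\}$. Send this simplex to the flag $(P_{I_j}/P_{I_0})_j$ marked by the pairs $(\bar v_i,\chi_i)$, with the discarding rules above. This defines a simplicial map $c_x\colon(\Delta^1)^m\to Z$.

The flag of a marked diagram is determined by its marking. So a $p$-simplex of $Z$ is exactly a sharbly together with one monotone surjection $[p]\to[1]$ for each vector. Thus $c_x$ maps the simplices outside the boundary of the cube bijectively to the simplices with underlying sharbly $x$. It maps the boundary to simplices with fewer vectors. The $c_x$ are therefore the characteristic maps of a CW structure, compatible with rank.

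On the face $\chi_i\equiv0$, the map $c_x$ is $c_{x\setminus i}$. On the face $\chi_i\equiv1$ it is $c_{x/i}$, unless some vector becomes zero, in which case it factors through a cube of smaller dimension. This gives the formula for $\bd$. The product carries $c_x\times c_y$ to $c_{xy}$.

On $\Delta^1$, the map $\Phi$ is the edge path $(0,0)\to(0,1)\to(1,1)$. Subdivision and realization commute with finite products, so on $(\Delta^1)^m$ it is the product of $m$ such paths. This map is cellular. It sends the top cell to the sum over $I$, with signs $\sgn(\sigma_I)$, of the product of two faces: the one on which the coordinates outside $I$ are $0$, and the one on which the coordinates in $I$ are $1$. Naturality of $\Phi$ gives the formula for $\Delta$. The ranks of $x|I$ and $x/I$ add up to that of $x$, so $\Phi$ is filtered.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Both maps commute with products by construction, and with $\Phi$ by naturality. The map $\Phi$ is filtered on $|N_\bullet Y|$ because it is filtered on $BK(R)$. Now apply Lemmas~\ref{lem:equiv} and~\ref{lem:cubes}.
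\end{proof}

\begin{remark}
Here is how to recover \cite[Theorem~1.1]{PP}. Let $R$ be a PID. In $\cS\otimes\Q$, impose antisymmetry and the relations $v_i\sim-v_i$. The bialgebra of \cite{AMP} is the part of this quotient spanned by sharblies with all $v_i\in P$. The quotient map and the inclusion respect \eqref{eq:formulas} and products. They are isomorphisms on $E^1$, since they come from maps between projective resolutions of Steinberg modules. Finally, when $v_1,\dots,v_n$ is a basis, the fundamental chain of its cube is the signed sum of the $n!$ complete flags that it spans. This is the apartment cycle, so our identification of $E^1$ with Steinberg homology is the one used in \cite{PP}.
\end{remark}

\section{A Hecke operator on sharblies}\label{sec:hecke}

From now on $R=\Z$, and all chains have real coefficients. Write $\cH=\bigoplus_n\cH_n=H(\cS,\bd_0)$. By Borel--Serre duality \cite{BS}, $\cH_n$ is finite-dimensional and vanishes in total degrees above $\binom{n+1}2$. It also vanishes in total degrees below $n$.

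Fix a prime $\ell$ and put $[n]_\ell=1+\ell+\dots+\ell^{n-1}$. On sharblies of rank $n$ define
\[
T_\ell[P;v_1,\dots,v_m]=\sum_{[P:P']=\ell}[P';v_1,\dots,v_m],\qquad D=T_\ell-[n]_\ell,\qquad\kappa=\ell^n.
\]
The sum has $[n]_\ell$ terms. These operators commute with $\bd_0$, and $\eps D=0$.

\begin{lemma}\label{lem:coder}
We have $\Delta D=(D\otimes\kappa+1\otimes D)\Delta$.
\end{lemma}

\begin{proof}
Let $P_I$ have rank $a$ and corank $b$. The sublattices $P'$ of index $\ell$ that contain $P_I$ correspond to the sublattices of index $\ell$ in $P/P_I$. Every other $P'$ surjects onto $P/P_I$ and meets $P_I$ in a sublattice of index $\ell$, and each such sublattice arises $\ell^b$ times. This proves the formula with $T_\ell$ in place of $D$. Now subtract $[a+b]_\ell=[a]_\ell\,\ell^b+[b]_\ell$.
\end{proof}

Write $\cH=\cH^0\oplus\cH^\times$, where $D$ is nilpotent on $\cH^0$ in each rank and invertible on $\cH^\times$.

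\begin{prop}\label{prop:acyclic}
The differential $d^1$ preserves both summands, and $(\cH^\times,d^1)$ is acyclic.
\end{prop}

\begin{proof}
By \eqref{eq:LR} and Lemma~\ref{lem:coder},
\[
\bd_LD=D\bd_L,\qquad\bd_RD=\ell D\bd_R.
\]
Let $\cH^\mu$ be the generalized $\mu$-eigenspace of $D$ on $\cH\otimes\mathbb C$. Then $\bd_L$ preserves $\cH^\mu$, while $\bd_R$ maps it to $\cH^{\mu/\ell}$. This proves the first claim.

The operator $\bd_L$ is a derivation of $\cH$, it has square zero because $\eps^2=0$, and it sends $e=[\Z;1]$ to $1$. Hence multiplication by $e$ contracts $(\cH,\bd_L)$, and each summand $(\cH^\mu,\bd_L)$ is acyclic. Filter $\cH^\times\otimes\mathbb C$ by $|\mu|$. This filtration is finite in each total degree. Since $\mu\ne0$, the operator $\bd_R$ strictly lowers it. The associated graded differential is therefore $\bd_L$, and the second claim follows.
\end{proof}

\section{Comparing with canonical forms}\label{sec:forms}

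Let $\cC=\bigoplus_n\cC_n$ be the cobar construction of $(\cS,\bd_0)$, graded by rank. It is the tensor algebra on symbols $\lin x$ of degree $|x|-1$, for sharblies $x$ of positive rank, with
\begin{equation}\label{eq:cobar}
d\lin x=-\lin{\bd_0x}+\sum(-1)^{|x'|}\lin{x'}\lin{x''}.
\end{equation}
The sum is over the reduced coproduct. Filtering by word length shows that $H(\cC_n)$ is finite-dimensional. In this section we construct an algebra map $\cC\to A$ and show that it is surjective on homology.

\subsection{A complex of permutohedra}

The use of permutohedra to realize cobar constructions of cubical chains is classical; compare \cite{Baues}. For an ordered set $E$ with $m\ge1$ elements, let $\Pi_E$ be the permutohedral compactification of $\R_{>0}^E/\R_{>0}$. It is a manifold with corners, homeomorphic to a closed ball. Each numbering of $E$ gives a chart $[0,\infty)^{m-1}$ with coordinates $s_c=t_{c+1}/t_c$. For $\emptyset\ne I\subsetneq E$ there is a facet $\Pi_I\times\Pi_{E\setminus I}$, on which the $t_i$ with $i\in I$ dominate the others. Forgetting some of the $t_i$ defines smooth maps between these spaces.

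In the coordinates $\log t_i$, orient $\Pi_E$ so that $(1,\dots,1)$ followed by a positive frame is positive in $\R^E$. The indicator vector of $I$ points outward at the facet $I$, which gives
\begin{equation}\label{eq:facets}
\bd\Pi_E=\sum_I(-1)^{|I|}\sgn(\sigma_I)\;\Pi_I\times\Pi_{E\setminus I}.
\end{equation}
For a list of vectors $x$, we write $\Pi_x$ for the permutohedron on its index set.

Let $P=\Z^n$ and $V=\Q^n$. We define a CW complex $\cK=\cK(V)$. It has a cell $\prod_j\Pi_{x_j}$ for each flag $0=V_0\subsetneq\dots\subsetneq V_r=V$ and each choice of spanning lists $x_j$ of nonzero vectors in $V_j/V_{j-1}$. The facet $I$ of a factor $\Pi_x$ is attached by projection to $\Pi_{x|I}$ if $I$ spans. Otherwise we refine the flag by the span of $I$ and map the facet to $\Pi_{x|I}\times\Pi_{x/I}$, forgetting the coordinates of the vectors that become zero.

These rules agree on intersections of facets. Indeed, on the face of a chain $I_1\subset I_2\subset\cdots$, they refine the flag by the spans of the $I_j$, and retain an index in $I_j\setminus I_{j-1}$ exactly when its vector is outside the span of $I_{j-1}$.

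The group $\GL(V)$ permutes the cells. The stabilizer of a cell is the unipotent radical attached to its flag, and it fixes the cell pointwise. Flags of saturated sublattices split, so $\GL(P)$-orbits of cells are words in sharblies. Comparing \eqref{eq:cobar} with \eqref{eq:facets} gives
\[
\cC_n=C_*\bigl(\GL(P)\backslash\cK\bigr).
\]
Summing over sublattices of index $\ell$ defines $T_\ell$, and hence $D$, on $\cC_n$. The count in Lemma~\ref{lem:coder} shows that
\begin{equation}\label{eq:der}
D\lin x=\lin{Dx},\qquad D(ab)=D(a)\kappa(b)+aD(b).
\end{equation}

\subsection{Integration}

For a spanning list $x$ in $V$, define $Q_x$ from the interior of $\Pi_x$ to $X$ by
\[
Q_x(t)=\sum_it_i\,v_iv_i^{\mathsf T}.
\]
The following lemma is essentially due to Brown \cite{Brown1,Brown2}. We give a proof in the form we need.

\begin{lemma}\label{lem:extend}
The form $Q_x^*\omega_g$ extends smoothly to $\Pi_x$, and its restriction to the facet $I$ is $Q_{x|I}^*\omega_g+Q_{x/I}^*\omega_g$. The map $Q_x$ extends continuously to $\Pi_x\to\overline X$, and its composite with $\overline X\to\widehat X$ is $(Q_{x|I},Q_{x/I})$ on the facet $I$. In both statements the term $x/I$ is omitted if $I$ spans.
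\end{lemma}

\begin{proof}
Work in the chart of a numbering, with $t_1=1$. Take as a basis the vectors $v_{j_1},\dots,v_{j_n}$ that are not in the span of their predecessors. The $k$th coordinate $v_{ik}$ of $v_i$ then vanishes for $i<j_k$. Put $\lambda=\diag(t_{j_1},\dots,t_{j_n})$ and $N=Q_x\lambda^{-1}$. The entries
\[
N_{kl}=\sum_{i\ge\max(j_k,j_l)}(t_i/t_{j_l})\,v_{ik}v_{il}
\]
are polynomials in the $s_c$. Since $Q_x-\lambda$ is positive semidefinite, the principal minors of $N$ are at least $1$ on the whole chart. On the facet $s_c=0$, where $I=\{1,\dots,c\}$, the matrix $N$ is block upper triangular. Its diagonal blocks are the corresponding matrices for $x|I$ and $x/I$.

The matrix $Q_x^{-1}dQ_x$ is conjugate to $N^{-1}dN+\lambda^{-1}d\lambda$. Write the latter as $\Theta+\pi\,d\log s_c$, where $\pi$ projects to the second block and $\Theta$ has no pole along $s_c=0$. For $k=2g-1$,
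\[
Q_x^*\omega_g=\tr\Theta^k+k\,d\log s_c\wedge\tr(\pi\Theta^{k-1}).
\]
The pullback of $\Theta$ to $s_c=0$ is block triangular, and the trace of a positive even power of a matrix of one-forms is zero. So $\tr(\pi\Theta^{k-1})$ pulls back to zero. The second summand therefore has no pole along $s_c=0$ and restricts to zero there. As this holds for every $c$, the form is smooth. The restriction of $\tr\Theta^k$ is the sum of the traces of the two blocks. Adding a scalar one-form to a block does not change its trace, by the same identity for even powers. This proves the first statement.

If $Q_x=uau^{\mathsf T}$, then $N=u\cdot a\lambda^{-1}\cdot\lambda u^{\mathsf T}\lambda^{-1}$ is the upper--diagonal--lower factorization of $N$. By the bound on minors, $u$ and $a\lambda^{-1}$ are continuous on the chart, and $a\lambda^{-1}$ has positive diagonal entries. Thus the corner coordinates $u$ and $a_{k+1}/a_k$ are continuous, and $a_{k+1}/a_k$ vanishes exactly where $t_{j_{k+1}}/t_{j_k}$ does. When $N$ is block upper triangular, the diagonal blocks of its factorization are the factorizations of its diagonal blocks. This proves the second statement.
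\end{proof}

Assign to $\omega_g$ the form $\sum_jQ_{x_j}^*\omega_g$ on the cell $\prod_j\Pi_{x_j}$, and extend multiplicatively to $\Omega_n$. By the lemma, each element of $\Omega_n$ gives a family of closed forms on the cells of $\GL(P)\backslash\cK$, compatible with the attaching maps. Integration over cells defines
\[
\iota\colon\cC\longrightarrow A.
\]
By Stokes' theorem $\iota d=0$, and by Fubini's theorem $\iota$ is an algebra map. The integrals do not depend on the lattice, so $\iota D=0$.

\begin{prop}\label{prop:onto}
The map $\iota\colon H(\cC_n)\to A_n$ is surjective.
\end{prop}

\begin{proof}
We have $\iota\lin e=\xi$, and multiplication by $\xi$ maps $A_{n-1}$ onto $A_n$ when $n=1$ or $n$ is even. So we may assume that $n\ge3$ is odd. Let $\nu=\omega_3\cdots\omega_n$ be the volume form. Its degree is $w=\binom{n+1}2-1$.

We first construct a cycle on which $\nu$ is nonzero; compare \cite{AGM}. The cones of the Voronoi fan are spanned by the $vv^{\mathsf T}$, where $v$ runs over the minimal vectors in $P$ of a positive definite form. There are finitely many cones modulo the congruence subgroup $\Gamma(3)$. Two minimal vectors of the same form that are congruent modulo $3$ are equal, since otherwise a third of their difference would be shorter. Choose representatives for the nonzero elements of $P/3P$ up to sign, and order them. This fixes the sign of each $v$ and orders the rays of each cone, in a $\Gamma(3)$-invariant way. The associated pulling triangulations form a $\Gamma(3)$-invariant triangulation of the fan, and each top simplex is an ordered spanning list.

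Let $z_0\in\cS$ be the sum of these lists modulo $\Gamma(3)$, with signs given by the orientation $\nu$. A facet whose vectors span meets $X$, so it lies in exactly two top simplices. Hence $\bd_0z_0=0$. The integral of $\nu$ over $z_0$ is the volume of $\Gamma(3)\backslash X$, which is positive.

The boundary $d\lin{z_0}$ is a cycle of degree $w-1$ in the subcomplex of $\cC_n$ spanned by words of length $r\ge2$. Filtering by length shows that this subcomplex has no homology above degree
\[
\max\sum_{j=1}^r\Bigl(\binom{n_j+1}2-1\Bigr)\le w-2,
\]
where the maximum is over $n=n_1+\dots+n_r$ with $r\ge2$. So we may add words of length at least two to $\lin{z_0}$ to get a cycle $z$. The form $\omega_n$ vanishes on the cells of such words. Therefore $\int_z\nu\ne0$.

Next, on any finite subcomplex of $\GL(P)\backslash\cK$, integration is a quasi-isomorphism from compatible families of smooth forms to cellular cochains. This is the usual de Rham argument \cite[Section~7]{Sullivan}. When one cell is attached, restriction of families is surjective, because compatible forms on the facets of a manifold with corners extend. The kernel consists of the forms on the new cell that restrict to zero on every facet. Its cohomology is $\R$ in top degree, detected by integration, and the five lemma applies.

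If $\iota$ were not surjective on homology, some nonzero homogeneous $\omega\in\Omega_n$ would integrate to zero on all cycles. Then $\omega=d\beta$ for a compatible family $\beta$ on a finite subcomplex containing $z$. Choose $\omega'\in\Omega_n$ with $\omega\omega'=\nu$. Then $\int_z\nu=\int_zd(\beta\wedge\omega')=0$, a contradiction.
\end{proof}

\section{Comparing with the reductive Borel--Serre compactification}\label{sec:rbs}

Every cell of $\cK$ is the image of a face of some $\Pi_x$ with $x$ a list in $V$: lift the lists $x_j$ to $V$ and concatenate them. By Lemma~\ref{lem:extend}, the maps $Q_x$ therefore descend to a continuous $\GL(V)$-equivariant map $f\colon\cK\to\widehat X$. It sends the open cells of each flag into the stratum of that flag.

\begin{lemma}\label{lem:rbs}
For every neat congruence subgroup $\Gamma$, the map $\Gamma\backslash\cK\to\Gamma\backslash\widehat X$ induces an isomorphism on cohomology.
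\end{lemma}

\begin{proof}
Let $\bd\cK$ be the union of the cells whose flag has length at least two. The relative chain complex of $(\cK,\bd\cK)$ is a shift of $\Sh(V)$. Thus both sides of the induced map
\begin{equation}\label{eq:collapse}
\cK/\bd\cK\longrightarrow\overline X/\bd\overline X
\end{equation}
have reduced homology $\St(V)$, in degree $n-1$. If $x$ is a basis, then $Q_x$ carries the facet $I$ into the closed face of $\overline X$ indexed by the span of $I$. Hence it carries $\bd\Pi_x$ to the apartment class of $x$, up to a sign that depends only on $n$. So \eqref{eq:collapse} is a homology isomorphism. For $n=1$ this is immediate, with the quotients understood to add a basepoint.

Now filter $\Gamma\backslash\cK$ and $\Gamma\backslash\widehat X$ by the length of the flag. On both sides, the filtration quotients are wedges indexed by the $\Gamma$-orbits of flags. Fix a flag, and let $\Gamma_L$ be the image of its stabilizer in $\prod_j\GL(V_j/V_{j-1})$. On the side of $\widehat X$, the corresponding summand is the one-point compactification of $\Gamma_L\backslash\prod_jX(V_j/V_{j-1})$. The map on summands is thus the quotient by $\Gamma_L$ of the smash product of the maps \eqref{eq:collapse} for the spaces $V_j/V_{j-1}$.

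This smash product is a homology isomorphism of $\Gamma_L$-CW complexes. The actions are free away from the basepoints, on the target because $\Gamma$ is neat. So it remains a homology isomorphism on quotients. The filtrations are finite, and the lemma follows.
\end{proof}

\begin{prop}\label{prop:key}
Every nonzero eigenvalue of $D$ on $H(\cC_n)$ has negative real part. The map $\iota$ restricts to an isomorphism from the generalized kernel of $D$ on $H(\cC_n)$ to $A_n$.
\end{prop}

\begin{proof}
For $n=1$, the space $H(\cC_1)$ is spanned by $\lin e$, so $\iota$ is an isomorphism and $D=0$ on it. Assume $n\ge2$, and fix $p>1$ as in Theorem~\ref{thm:zucker}.

The isomorphisms of Lemma~\ref{lem:rbs} and Theorem~\ref{thm:zucker} are natural for inclusions of congruence subgroups and for translation by $\GL(V)$. Take the colimit over $\Gamma$ and then take $\GL(P)$-invariants. The latter operation is exact here, since each vector has a finite orbit. We obtain
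\[
H^*(\cC_n)\cong H^*(W),
\]
where $W$ is the Banach complex of $\GL(P)$-invariant forms $\eta$ on $X$ such that $\eta$ and $d\eta$ are $L^p$ modulo $\GL(P)$.

Choose $\gamma_i\in\GL(V)$ so that the $\gamma_iP$ are the sublattices of index $\ell$. On invariant cochains of $\cK$, the transpose of $T_\ell$ is $\sum_i\gamma_i$. Hence $T_\ell/[n]_\ell$ corresponds to the averaging operator
\[
U\eta=\frac1{[n]_\ell}\sum_i\gamma_i\eta
\]
on $W$. Normalize $L^p$-norms at every level by the total volume. Each $\gamma_i$ is then an isometry, so $U$ is a contraction.

Suppose that $\eta$ is a $\GL(P)$-invariant $L^p$ form with $U\eta=\eta$. By strict convexity of the norm, $\gamma_i\eta=\eta$ for all $i$. Then $\eta$ is fixed by $\GL_n(\Z)$ and by $\diag(\ell,1,\dots,1)$. The group that these generate contains all elementary matrices over $\Z[1/\ell]$, so its closure contains $\SL_n(\R)$. Translation is continuous on locally $L^p$ forms, and therefore $\eta\in\Omega_n$. By the mean ergodic theorem for contractions of reflexive Banach spaces, it follows that for every $\eta\in W$ the means
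\[
\frac1k\bigl(\eta+U\eta+\dots+U^{k-1}\eta\bigr)
\]
converge in $L^p$ to an element of $\Omega_n$.

Since $H^*(W)$ is finite-dimensional and $W$ is a Banach complex, the exact forms are a closed subspace of the closed forms. So $H^*(W)$ is a finite-dimensional normed space on which $U$ is a contraction. The eigenvalues of $U$ therefore lie in the closed unit disk, and $U$ has no nontrivial Jordan block with eigenvalue $1$. As $D$ corresponds to $[n]_\ell(U-1)$, the first claim follows.

If $U$ fixes the class of a closed form $\eta$, then all the means above represent this class, and so does their limit. Thus the generalized kernel of $D$ has dimension at most $\dim\Omega_n$. On the other hand, $\iota D=0$, so $\iota$ kills the summand on which $D$ is invertible. By Proposition~\ref{prop:onto}, it maps the generalized kernel onto $A_n$. Comparing dimensions finishes the proof.
\end{proof}

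\section{The pages of the Quillen spectral sequence}\label{sec:pages}

\subsection{A map of filtered algebras}

For $\omega\in\Omega$, define a functional on $\cS$ by
\[
\tau(\omega)(x)=\int_{\Pi_x}Q_x^*\omega
\]
for $x$ of positive rank, and by zero in rank zero. Note that $\tau(1)=\eps$. For $\omega$ of positive degree, the identity $\iota d=0$ and \eqref{eq:cobar} give
\[
\tau(\omega)\circ\bd_0=\sum(-1)^{|\omega'|+1}\tau(\omega')\tau(\omega''),
\]
where the sum is over the full coproduct of $\omega$. By \eqref{eq:LR}, the terms $1\otimes\omega$ and $\omega\otimes1$ contribute $-\tau(\omega)\circ\bd_L$ and $-\tau(\omega)\circ\bd_R$. Hence
\begin{equation}\label{eq:stokes}
\tau(\omega)\circ\bd=\sum(-1)^{|\omega'|+1}\tau(\omega')\tau(\omega''),
\end{equation}
now summed over the reduced coproduct. This is the analogue for sharblies of the Stokes formula in \cite{Brown1}.

Let $\cM$ be the cobar construction of $\Omega$. It is the free algebra on symbols $[\omega_J]$, with differential given by the right side of \eqref{eq:stokes}. Give $[\omega_J]$ rank $\max J$, and filter $\cM$ decreasingly by rank. The term of the differential that splits $J$ into $J'\sqcup J''$ raises rank by
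\begin{equation}\label{eq:jump}
\min(\max J',\max J'')\ge3 .
\end{equation}
The functional $\tau(\omega_J)$ vanishes in ranks below $\max J$. Thus $\tau$ is a map of filtered differential graded algebras from $\cM$ to the dual of $(\cS,\bd)$. We define $\alpha_J\in E_1$ to be the image of $[\omega_J]$. It is represented by the component of $\tau(\omega_J)$ in rank $\max J$.

If $x$ and $y$ have positive rank, then $Q_{xy}^*\omega_J$ is pulled back from $\Pi_x\times\Pi_y$, which has smaller dimension than $\Pi_{xy}$. So $\tau(\omega_J)(xy)=0$, and $\alpha_J$ is primitive. The class $\eps$ is also primitive. By \eqref{eq:jump} we have $d_1\alpha_J=0$, which says that $\alpha_J$ graded-commutes with $\eps$. Consequently the filtered chain map
\begin{equation}\label{eq:model}
\cM\otimes\Lambda[\eps]\longrightarrow\cS^\vee,\qquad a\otimes\eps^i\longmapsto\tau(a)\,\eps^i
\end{equation}
induces a map of Hopf algebras on first pages.

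\subsection{Koszul duality}

\begin{prop}\label{prop:koszul}
The map induced by \eqref{eq:model} on first pages is injective. Its image is the annihilator of $\cH^\times$.
\end{prop}

\begin{proof}
Consider the maps of differential graded coalgebras
\[
(\cS,\bd_0)\longrightarrow\BAR\cC\xrightarrow{\ \BAR\iota\ }\BAR A .
\]
The first is the unit of the bar--cobar adjunction, given by the iterated coproducts. It is a quasi-isomorphism because $\cS$ is connected for the rank grading \cite[Section~2.3]{LV}. Extend $D$ to $\BAR\cC$ by
\[
D[a_1|\cdots|a_r]=\sum_j[a_1|\cdots|a_{j-1}|Da_j|\kappa a_{j+1}|\cdots|\kappa a_r],
\]
and let it act by zero on $\BAR A$. By \eqref{eq:der}, this is a chain map. By Lemma~\ref{lem:coder} and $\iota D=0$, both arrows commute with $D$.

Fix a rank and filter the two bar constructions by word length. The first page for $\BAR\cC$ is a finite sum of finite-dimensional spaces $H(\cC_{n_1})\otimes\dots\otimes H(\cC_{n_r})$, up to shifts. An eigenvalue of $D$ on such a space is a combination, with positive coefficients, of eigenvalues on the factors. By Proposition~\ref{prop:key}, it is zero only if all of these are zero. So the generalized kernel is the tensor product of the generalized kernels, and it maps isomorphically to $A_{n_1}\otimes\dots\otimes A_{n_r}$. Taking generalized kernels is exact on finite-dimensional spaces, so the same holds on later pages and on the abutment.

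Thus $\cH\to H(\BAR A)$ is an isomorphism on $\cH^0$ and is zero on $\cH^\times$. Dually, we have an injective algebra map
\[
\Ext_A(\R,\R)\longrightarrow E_1
\]
whose image is the annihilator of $\cH^\times$. On cochains of bar length one, it sends $\omega\in\Omega_n$ to the rank $n$ component of $\tau(\omega)$, up to sign.

It remains to compute $\Ext_A(\R,\R)$. The algebra $A$ is free over $\R[\xi]$, with basis $1$ and the elements $y_J\xi^{\max J}$, where $y_J=\prod_{g\in J}y_g$. The product of any two of the latter is divisible by $\xi$. So the augmentation ideal of $\bar A=A/\xi A$ has square zero. It follows that $\Ext_{\bar A}(\R,\R)$ is the free algebra on the classes $a_J\in\Ext^1$ defined by $\omega_J\in\Omega_{\max J}$.

The multiplicative change-of-rings spectral sequence
\[
\Ext_{\bar A}\bigl(\R,\Ext_{\R[\xi]}(\R,\R)\bigr)\Longrightarrow\Ext_A(\R,\R)
\]
has two rows. It collapses, since the generator of $\Ext^1_{\R[\xi]}(\R,\R)$ is the restriction of the class $a\in\Ext^1_A(\R,\R)$ defined by $1\in\Omega_1$. Hence the monomials $a_{J_1}\cdots a_{J_r}a^i$, with $r\ge0$ and $i\in\{0,1\}$, form a basis of $\Ext_A(\R,\R)$. Up to sign, their images in $E_1$ are the monomials $\alpha_{J_1}\cdots\alpha_{J_r}\eps^i$. This proves the proposition.
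\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pages}]
By Theorem~\ref{thm:main}, we may work with the spectral sequence of $\cS$. Part (1) is Proposition~\ref{prop:koszul}, since the annihilator of $\cH^\times$ is the generalized kernel of the transpose of $D$.

For (2), the formula for $d_1$ comes from \eqref{eq:LR}, and we have seen that $d_1$ vanishes on $M$. By Proposition~\ref{prop:acyclic}, $M$ has an acyclic complement in $E_1$. So $M\cong E_2$.

Suppose that $d_1=0$, so that $E_1=M$. The signed count of generators $\alpha_J$ of rank $g$ is $1$ for $g=3$ and $0$ for $g>3$. The Euler characteristics of $M$ in the various ranks therefore have generating function $(1-t)/(1-t^3)$. In rank $12$ this gives $1$. By Borel--Serre duality, the Euler characteristic of $\cH_{12}$ is, up to sign, that of $H^*(\GL_{12}(\Z);\det)$. The latter is zero by Horozov's theorem \cite{Horozov} that the homological Euler characteristic of $\GL_n(\Z)$ with coefficients in a finite-dimensional rational representation vanishes for $n>10$. This contradiction shows that $d_1\ne0$.

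For (3), the map \eqref{eq:model} is an isomorphism on second pages, and hence on all later pages. It suffices to compute the spectral sequence of $\cM$. Let $\cM_g\subseteq\cM$ be the differential graded subalgebra generated by the $[\omega_J]$ with $\min J\ge g$, and let $M_g$ be its underlying algebra. By \eqref{eq:jump}, its spectral sequence has $d_r=0$ for $r<g$. The terms that raise rank by exactly $g$ are those with $J'=\{g\}$ or $J''=\{g\}$. They give the formula for $d_g$ in the statement.

To compute the homology of $(M_g,d_g)$, write $b_J=\alpha_J$ and $b'_J=\alpha_{\{g\}\cup J}$ for $\min J>g$, and write $\ad$ for the commutator with $\alpha_g$. By Lazard elimination, multiplication is an isomorphism
\[
\R\lin{\ad^ib_J,\ \ad^ib'_J:i\ge0,\ \min J>g}\otimes\R[\alpha_g]\xrightarrow{\ \cong\ }M_g .
\]
We have $d_g\alpha_g=0$ and $d_g(\ad^ib'_J)=\ad^{i+1}b_J$. By the K\"unneth theorem, the homology is $M_{g+2}\otimes\R[\alpha_g]$. The class $\alpha_g$ is central there, because $\ad b_J$ is a boundary.

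We now claim, by induction on odd $g$, that page $g-1$ for $\cM$ is $\R[\alpha_3,\dots,\alpha_{g-2}]\otimes M_g$, with the second factor coming from $\cM_g$. This is clear for $g=3$. Each $[\omega_h]$ is a cocycle in $\cM$, so $d_{g-1}$ and $d_g$ vanish on the first factor. On the second factor they are computed in $\cM_g$. The preceding paragraph then gives the claim for $g+2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:conj}]
By \cite{BCGP}, the Hopf algebra $W_0H_c^*(\cA;\R)$ is the subalgebra of $E_1$ consisting of the functionals that vanish on $e\cH$. It contains the $\alpha_J$, which are primitive of rank greater than one.

The classes in the conjecture are Brown's compactly supported classes \cite{Brown2}. They are evaluated on a locally finite cycle of Voronoi cells by integrating $\omega_J$ over the cells. The maps $Q_x$ realize the identification of $\cH_n$ with the locally finite homology of $\GL_n(\Z)\backslash X$, as in the proof of Lemma~\ref{lem:rbs}. Triangulating at level $\Gamma(3)$, as in Proposition~\ref{prop:onto}, turns a Voronoi cycle into a sharbly cycle with the same class and the same integrals. So Brown's classes are the $\alpha_J$, up to nonzero scalars. The corollary now follows from Theorem~\ref{thm:pages}(1).
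\end{proof}

\begin{remark}
Theorem~\ref{thm:pages} does not compute the summand $\cH^\times$, which contains the cuspidal cohomology. It shows that this summand is independent of $\ell$, is nonzero in rank $12$, and is cancelled entirely by $d^1$. In particular, we do not decide whether the $\alpha_g$ generate the diagonal of $W_0H_c^*(\cA;\R)$ \cite[Question~1.17]{BCGP}. Theorem~\ref{thm:main} applies to every ring of integers, but we have computed the later pages only for $\Z$.
\end{remark}

\end{document}
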